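\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,textwidth=15cm,textheight=25cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\cala}{\mathcal A}
\newcommand{\calc}{\mathcal C}
\newcommand{\calh}{\mathcal H}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Dco}{\mathcal D_{\mathrm{co}}}
\newcommand{\grp}[1]{\langle #1\rangle}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}

\begin{document}

\title{JSJ decompositions without finite presentation:\\ compatibility and chain conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Guirardel and Levitt constructed the compatibility JSJ deformation space for finitely presented groups, and for finitely generated groups under acylindricity hypotheses. We show that it exists whenever the usual JSJ deformation space does, and that both exist as soon as the allowed edge groups are covered by a Noetherian family of small subgroups. This applies to every finitely generated linear group, in any characteristic, over any family of subgroups not containing $F_2$ and relative to an arbitrary family. Finite generation alone is not enough: we construct a finitely generated torsion-free group with no compatibility JSJ decomposition over abelian subgroups.
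\end{abstract}

\section{Introduction}

Let $G$ be a finitely generated group, $\cala$ a family of subgroups closed under conjugation and passage to subgroups, and $\calh$ an arbitrary family of subgroups. An \emph{$(\cala,\calh)$-tree} is a $G$-tree with edge stabilizers in $\cala$ in which the groups of $\calh$ are elliptic. Guirardel and Levitt attach two objects to these data: the JSJ deformation space \cite{GL09} and the compatibility JSJ deformation space $\Dco$ \cite{GL10}. When $\Dco$ is irreducible, it contains a tree invariant under all automorphisms preserving $\cala$ and $\calh$ \cite[Section 4]{GL10}.

They prove existence in two situations (see also \cite{GL17}). In the first, $G$ is finitely presented and $\calh$ is a finite family of finitely generated subgroups \cite[Theorem 1.2 and Subsection 4.3]{GL10}. In the second, the trees can be made uniformly acylindrical; this covers one-ended torsion-free CSA groups, limit groups over hyperbolic groups, and relatively hyperbolic groups with small parabolic subgroups \cite[Theorem 1.5]{GL10}.

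Our first aim is to decide whether finite generation suffices for $\Dco$ to exist. Our second is an existence theorem which needs neither finite presentation nor acylindricity.

\subsection*{Compatibility}

An $(\cala,\calh)$-tree is \emph{universally elliptic} if its edge stabilizers are elliptic in all $(\cala,\calh)$-trees, and \emph{universally compatible} if it has a common refinement with each of them. A \emph{JSJ tree} is a universally elliptic tree dominating all the others. Likewise, $\Dco$ is the deformation space of a universally compatible tree dominating all the others.

\begin{thm}\label{A}
Let $G$ be finitely generated, and let $\cala,\calh$ be arbitrary. If there is a JSJ tree over $\cala$ relative to $\calh$, then $\Dco$ exists.
\end{thm}

Dunwoody's inaccessible group \cite{Dun93} has no JSJ tree over finite groups. Universal compatibility is much more restrictive than universal ellipticity, so one could still hope that $\Dco$ always exists. It does not.

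\begin{thm}\label{B}
There is a finitely generated torsion-free group $G$ with the following property. If $\cala$ contains all finitely generated abelian subgroups of $G$, and no group of $\cala$ contains $F_2$, then $G$ has no compatibility JSJ deformation space over $\cala$.
\end{thm}

\subsection*{Chain conditions}

A subgroup is \emph{small} in a tree if it fixes a point, fixes an end, or preserves a line. A group not containing $F_2$ is small in every tree.

\begin{dfn}\label{cover}
A \emph{Noetherian cover} of $\cala$ (relative to $\calh$) is a family $\calc$ of subgroups of $G$, closed under conjugation and under intersections of non-empty subfamilies, such that:
\begin{enumerate}
\item each group of $\cala$ is contained in a group of $\calc$;
\item each group of $\calc$ is small in all $(\cala,\calh)$-trees;
\item $\calc$ contains no infinite strictly increasing chain.
\end{enumerate}
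\end{dfn}

No chain condition is imposed on $\cala$ itself, which may contain groups such as $\Z[1/2]$ or $\mathbb F_p[t]$. Our main result is the following.

\begin{thm}\label{C}
Let $G$ be finitely generated, and let $\calh$ be arbitrary. If $\cala$ has a Noetherian cover, then the JSJ deformation space and the compatibility JSJ deformation space of $G$ over $\cala$ relative to $\calh$ both exist.
\end{thm}

\begin{thm}\label{D}
Let $G$ be finitely generated, and let $\calh$ be arbitrary. Both deformation spaces exist in each of the following cases.
\begin{enumerate}
\item $G$ is linear over a field, and no group of $\cala$ contains $F_2$.
\item $G$ is equationally Noetherian, and the groups of $\cala$ satisfy a common non-trivial law.
\item $G$ satisfies the chain condition on centralizers, and the groups of $\cala$ are abelian.
\item $G$ is $K$-CSA, and the groups of $\cala$ are virtually abelian.
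\item $G$ is relatively hyperbolic, its parabolic subgroups are small in $(\cala,\calh)$-trees, and the groups of $\cala$ are elementary.
\end{enumerate}
\end{thm}

Cases 3 to 5 contain the existence statements for both deformation spaces in \cite[Theorem 1.5]{GL10}, now without one-endedness. Case 1 implies that \emph{every finitely generated linear group is accessible}. In characteristic $0$ this follows from Linnell's theorem \cite{Lin83}; we know of no earlier proof in positive characteristic. Neither hypothesis of case 1 can be removed (Theorem \ref{B} and Remark \ref{sharp}).

Theorem \ref{C} rests on an accessibility statement.

\begin{thm}\label{E}
Let $G$ be finitely generated, and suppose that $\cala$ has a Noetherian cover. Let $T_1\leftarrow T_2\leftarrow\cdots$ be a sequence of refinements of $(\cala,\calh)$-trees. There is a tree $S$ whose elliptic subgroups are exactly the subgroups elliptic in every $T_i$, and each of whose edge stabilizers fixes an edge in some $T_i$.
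\end{thm}

The closest earlier result is in Dunwoody's work on folding sequences \cite{Dun98}. He approximates such a sequence by groups $G_n$ acting on simplicial trees, and shows that either $G_n\simeq G$ for large $n$, or $G$ contains an infinite increasing chain of subgroups of edge stabilizers. The case $\calc=\cala$ of Theorem \ref{E} should therefore be regarded as essentially his. What is new here is that such chains are allowed, as they must be for linear groups. Related bounds are due to Sela \cite{Sel97} and Weidmann \cite{Wei07} for acylindrical actions, to Hill \cite{Hil21} for actions which are acylindrical away from a family of finite height, and to Fioravanti \cite{Fio25} for special groups split over centralizers.

Like Dunwoody and Weidmann, we follow a complexity along the folds of Bestvina and Feighn \cite{BF91a}. Our complexity only sees a closure of each edge group, its \emph{hull}. Minimizing it yields a tree whose edge groups are hulls. Its vertex groups are too large, and we split them by a ping-pong argument, which is where smallness is needed.

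This paper is only about existence. We do not extend the description of flexible vertices given in \cite{GL10}.

After the preliminaries, Part \ref{p1} proves Theorems \ref{A} and \ref{B}, Part \ref{p2} proves Theorems \ref{C} and \ref{E}, and Part \ref{p3} proves Theorem \ref{D}.

\section{Preliminaries}

\subsection{Trees and smallness}

Trees are simplicial, actions have no inversion, and maps are equivariant and linear on edges. Actions of $G$ are minimal, apart from some auxiliary trees in Sections \ref{example}, \ref{folding} and \ref{refining}. We write $G_x$ for the stabilizer of $x$, and $\ell_T$ for the length function of $T$.

A subgroup which is not small in $T$ acts \emph{irreducibly}, and contains $F_2$. Suppose that all elements of a subgroup $H$ are elliptic but $H$ is not. Then $H$ preserves no line and fixes a unique end. Given a ray to this end, $H$ is the increasing union of the subgroups fixing its subrays pointwise.

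\subsection{Domination, refinements, compatibility}

A tree $S$ \emph{dominates} $T$ if there is a map $S\to T$, or equivalently if subgroups elliptic in $S$ are elliptic in $T$. Trees dominating each other are in the same \emph{deformation space}. We say that $S$ \emph{refines} $T$ if $T$ is obtained by collapsing edges of $S$. Two trees are \emph{compatible} if they have a common refinement; the edge stabilizers of each are then elliptic in the other. A tree is \emph{reduced} if no edge $e=uv$ with $u,v$ in distinct orbits has $G_e=G_u$. Any tree collapses to a reduced tree in its deformation space.

\begin{rem}\label{coll}
A map $S\to T$ is constant on any edge whose stabilizer fixes no edge of $T$. So $S$ still dominates $T$ after an invariant set of such edges is collapsed.
\end{rem}

\begin{lem}[{\cite[Section 3]{GL09}}]\label{std}
Suppose that the edge stabilizers of $S$ are elliptic in $T$.
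\begin{enumerate}
\item There is a refinement of $S$ whose elliptic subgroups are those elliptic in both $S$ and $T$, and each of whose edge stabilizers fixes an edge in $S$ or in $T$.
\item If all elements elliptic in $S$ are elliptic in $T$, then $S$ dominates $T$.
\end{enumerate}
\end{lem}

\begin{lem}[{\cite[Section 3]{GL10}}]\label{arith}
\begin{enumerate}
\item A non-trivial collapse of an irreducible tree is irreducible. A non-trivial collapse of a reducible tree $T$ is in the deformation space of $T$.
\item Pairwise compatible irreducible trees $T_1,\dots,T_n$ have a common refinement $T_1\vee\dots\vee T_n$, no edge of which is collapsed in every $T_i$. Its elliptic subgroups are those elliptic in every $T_i$. It is compatible with any irreducible tree compatible with every $T_i$.
\item Let $T_k,T,U$ be irreducible, with $\ell_{T_k}\to\ell_T$ pointwise. If each $T_k$ is compatible with $U$, so is $T$.
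\end{enumerate}
\end{lem}

\subsection{Dunwoody's accessibility}

We use the relative form of Dunwoody's theorem \cite{Dun85}; see \cite[Sections 4 and 5]{GL09} or \cite[Section 2]{GL17}.

\begin{prop}\label{dun}
Let $\Gamma$ be finitely presented, and let $\mathcal K$ be a finite family of finitely generated subgroups. Given a sequence of refinements of $\Gamma$-trees in which the groups of $\mathcal K$ are elliptic, there is a $\Gamma$-tree which dominates all of them and in which the groups of $\mathcal K$ are elliptic.
\end{prop}

\part{Compatibility}\label{p1}

\section{From the JSJ tree to the compatibility JSJ space}

We adapt the limiting argument of \cite[Subsection 4.1]{GL10}. Working with reduced trees shortens it, and comparing the limit with a JSJ tree takes care of an arbitrary $\calh$.

\begin{proof}[Proof of Theorem \ref{A}]
Let $S$ be a JSJ tree. We may assume that some universally compatible tree is non-trivial. If it is reducible, there is only one non-trivial deformation space by Lemma \ref{arith}(1), and we are done. Otherwise all non-trivial $(\cala,\calh)$-trees are irreducible.

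Since $G$ is countable, there are non-trivial universally compatible trees $U_1,U_2,\dots$ such that any element hyperbolic in some universally compatible tree is hyperbolic in some $U_k$. Let $T_k$ be a reduced collapse of $U_1\vee\dots\vee U_k$ in the same deformation space. It is universally compatible, hence dominated by $S$.

Let $d$ be the largest valence in $S/G$. We claim that $\ell_{T_k}\le(2d+1)\ell_S$. Let $Z_v$ be the preimage of a vertex $v\in S$ in $S\vee T_k$. As $G_v$ is elliptic in $S\vee T_k$, it fixes a vertex $c\in Z_v$. Consider a vertex $u\ne c$ of $Z_v$, and the edge $e$ from $u$ towards $c$. Then $G_u=G_e$, and the endpoints of $e$ lie in distinct orbits. If all edges at $u$ were in $Z_v$, none of them would be collapsed in $T_k$, and $e$ would show that $T_k$ is not reduced. So $u$ is incident to an edge outside $Z_v$. Hence $Z_v\setminus\{c\}$ has at most $d$ orbits of vertices under $G_v$, and $Z_v$ has diameter at most $2d$. The claim follows.

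A subsequence of $\ell_{T_k}$ therefore converges to an integer-valued function. By \cite{CM87} it is the length function of a tree $T$, which is simplicial. The hyperbolic elements of $T$ are those hyperbolic in some universally compatible tree. In particular $T$ is irreducible, and by Lemma \ref{arith}(3) it is compatible with every $(\cala,\calh)$-tree.

We now apply Lemma \ref{std}(2) twice. First, $S$ dominates $T$, so the groups of $\calh$ are elliptic in $T$. Second, $T$ dominates every universally compatible tree. Collapse the edges of $T$ whose stabilizer is not in $\cala$. The result is a universally compatible $(\cala,\calh)$-tree, and it dominates all the others by Remark \ref{coll}.
\end{proof}

\section{A group with no compatibility JSJ space}\label{example}

The construction follows the pattern of the inaccessible groups of \cite{BF91b,Dun93}. The vertex groups are chosen rigid enough to force universal compatibility.

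\subsection{The construction}

Let $W$ be the figure-eight knot group. It is a torsion-free lattice in $PSL_2(\mathbb C)$, generated by two meridians $y,y'$ with $yy'$ loxodromic \cite{Ril75}. Its maximal abelian subgroups are malnormal, and its non-abelian subgroups contain $F_2$. It does not split over an abelian subgroup, since the knot exterior contains no essential sphere, disc, annulus or torus. Let $\grp{y,z}\simeq\Z^2$ be the peripheral subgroup containing $y$, and $\grp x$ the maximal cyclic subgroup containing $yy'$. These are non-conjugate maximal abelian subgroups, and $W=\grp{x,y}$.

Let $B$ be free abelian with basis $y_1,y_2,\dots$, and let $B_n=\grp{y_1,\dots,y_n}$. For $n\ge1$ take a copy $W_n$ of $W$, with elements $x_n,y_n,z_n$, and set
\[V_n=B_{n-1}\times W_n,\qquad K_n=B_{n-1}\times\grp{y_n,z_n}=B_n\times\grp{z_n}.\]
Embed $K_n$ in $V_{n+1}$ by the identity on $B_n$ and $z_n\mapsto x_{n+1}$. Embed $B$ in the base group of $\Z\wr\Z$, hence in $H=(\Z\wr\Z)\times F_2\times F_2$. Define
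\[G=(V_1*_{K_1}V_2*_{K_2}\cdots)*_BH.\]
This group is torsion-free. We have $V_{n+1}=\grp{K_n,B_{n+1}}$, so $G$ is generated by $H$ and $x_1$. Let $T_n$ be the Bass--Serre tree of
\[G=V_1*_{K_1}\dots*_{K_{n-1}}V_n*_{K_n}J_n,\qquad J_n=\grp{H,V_{n+1},V_{n+2},\dots}.\]

\begin{lem}\label{apart}
Fix $m$. Let $E,E'$ be the stabilizers of two distinct edges of $T_m$; or an edge stabilizer of $T_m$ and a conjugate of $B$; or two conjugates of $B$ fixing distinct vertices of $T_m$. Then $\grp{E,E'}$ contains $F_2$.
\end{lem}

\begin{proof}
We work in $T_{m+1}$. At a vertex with group $V_j$, two distinct edges have stabilizers $B_{j-1}\times A$ and $B_{j-1}\times A'$, where $A\ne A'$ are maximal abelian subgroups of $W_j$. These stabilizers generate a group containing $F_2$, and their intersection has infinite index in both.

Consequently, if $e$ is an edge coming from $T_m$, every finite index subgroup of $G_e$ has fixed set $e$. Every finite index subgroup of $B$ has infinite rank, so it only fixes the vertex with group $J_{m+1}$, and no translate of this vertex lies on $e$. Thus either $E$ and $E'$ stabilize adjacent edges, a case just treated, or their fixed sets are disjoint. In the latter case $\grp{E,E'}$ fixes no point. It fixes no end and preserves no line, since a subgroup of index at most $2$ in $E$ would then fix a ray. So it acts irreducibly.
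\end{proof}

\subsection{Splittings of $G$}

\begin{proof}[Proof of Theorem \ref{B}]
The $T_n$ are $\cala$-trees. We show that any $\cala$-tree $U$ is compatible with all of them, but does not dominate all of them.

The group $W_j$ fixes a unique vertex $v_j$ of $U$, so $V_j$ fixes $v_j$. Next consider $H$. If its first $F_2$ factor contained a hyperbolic element, the commutator subgroup of the second would fix the axis, which is impossible. So the first factor fixes a unique vertex $h$, and $H$ fixes $h$.

The segment $[v_j,v_{j+1}]$ is fixed by $K_j$. By Lemma \ref{apart}, no two of these segments share an edge, so their concatenation is geodesic. Suppose that it is an infinite ray. Then some non-degenerate $[v_j,v_{j+1}]$ lies in $[h,v_{j+1}]$, which is fixed by $B_{j+1}$. So $V_{j+1}=\grp{K_j,B_{j+1}}$ fixes an edge, a contradiction.

Hence, for all large $m$, the vertices $v_j$ with $j>m$ are equal to a single vertex $v$. In particular $\grp{V_{m+1},V_{m+2}}$ is elliptic in $U$, so $U$ does not dominate $T_{m+1}$.

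The segment $[v,h]$ is fixed by $B$, and its $J_m$-translates form a subtree $U_m\subset U$. Blow up the vertex of $T_m$ with group $J_m$ to $U_m$, attaching the edge with group $K_m$ at $v$. The resulting tree $R$ has a map to $U$ which is the inclusion on $U_m$ and sends the vertex with group $V_j$ to $v_j$. Distinct edges of $R$ have images with no edge in common. This is clear within a translate of $U_m$, and follows from Lemma \ref{apart} in all other cases. So the map preserves alignment, and a subdivision of $R$ refines both $U$ and $T_m$. Since $m$ is arbitrarily large, $U$ is compatible with every $T_n$.
\end{proof}

\begin{rem}\label{sharp}
Write $G=F/N$ with $F$ free of finite rank, and let $\cala$ consist of the subgroups of $F$ with abelian image in $G$. An elliptic normal subgroup acts trivially on a minimal tree. So the $(\cala,\{N\})$-trees of $F$ are the trees of $G$ with abelian edge stabilizers, and neither deformation space exists for $F$ relative to $\{N\}$. Thus smallness cannot be dropped from Theorem \ref{D}(1), even for free groups. Nor can the restriction on $\calh$ be dropped from the existence theorem for finitely presented groups.
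\end{rem}

\part{Accessibility under a chain condition}\label{p2}

\section{Introduction}

We first explain why Theorem \ref{E} implies the main theorem.

\begin{proof}[Proof of Theorem \ref{C}]
Choose universally elliptic trees $U_1,U_2,\dots$ such that any element hyperbolic in some universally elliptic tree is hyperbolic in some $U_i$. Lemma \ref{std}(1) gives a sequence of refinements of universally elliptic $(\cala,\calh)$-trees $T_i$, with $T_i$ dominating $U_i$. The tree $S$ of Theorem \ref{E} is a universally elliptic $(\cala,\calh)$-tree, and it is a JSJ tree by Lemma \ref{std}(2). Theorem \ref{A} then provides $\Dco$.
\end{proof}

For the rest of this part we fix a Noetherian cover $\calc$ and a sequence $T_1\leftarrow T_2\leftarrow\cdots$, which we may assume non-trivial. We view edges of $T_i$ as edges of $T_j$ for $j\ge i$. Let $L$ be the inverse limit of the vertex sets of the $T_i$, and write $p_i\in T_i$ for the image of $p\in L$.

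An element or subgroup is \emph{bounded} if it is elliptic in every $T_i$. A bounded subgroup fixes a point of $L$: if it fixes $p_i$, it fixes a vertex in the preimage of $p_i$ in $T_{i+1}$. A subgroup is \emph{locally bounded} if all its elements are bounded. It is \emph{small} if it is small in every $T_i$, or equivalently in $T_i$ for all large $i$.

A subgroup is \emph{thin} if it is bounded and contained in a group of $\calc$. Any subgroup fixing an edge of some $T_i$ is thin. So a bounded subgroup which is not thin fixes a unique point of $L$.

A subgroup $M$ is \emph{dihedral} if it preserves a line in some $T_i$ and acts on it as $D_\infty$. It then does so in every $T_j$ with $j\ge i$, with the same kernel $M^0$. A subgroup of $M$ is bounded exactly when its image in $M/M^0\simeq D_\infty$ is finite. A small group $M$ which is not dihedral fixes a point or an end of each $T_i$. Its bounded elements therefore form a subgroup $M^b$, and none of its subgroups is dihedral.

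\section{Hulls}

For $A$ thin, let $\ol A$ be the smallest group of $\calc$ containing it. We shrink $\ol A$ to control its action on the $T_i$.

\begin{lem}\label{hull}
One can assign to each thin group $A$ a small group $\wh A\supset A$, its \emph{hull}, compatibly with conjugation, so that:
\begin{enumerate}
\item if $A$ is bounded and $A\subset\wh B$, then $A$ is thin and $\wh A\subset\wh B$;
\item there is no infinite strictly increasing chain of hulls;
\item a hull $M$ is locally bounded or dihedral; in the latter case, the hull of $M^0$ is dihedral and has index at most $2$ in $M$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $M=\ol A$, and define
\[\wh A=\begin{cases}
M^b&\text{if $M$ is not dihedral,}\\
AM^0&\text{if $M$ is dihedral and $\ol{M^0}$ is not,}\\
M&\text{if $M$ and $\ol{M^0}$ are both dihedral.}
\end{cases}\]
In the first two cases $\wh A$ is locally bounded. In the third, the hull of $M^0$ is $\ol{M^0}$. Its image in $D_\infty$ is normal and contains a reflection, so has index at most $2$. This proves (3).

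For (1), let $N=\ol B$, so that $M\subset N$. The claim is clear if $B$ falls under the first or third case. Assume that it falls under the second. Then $\ol{N^0}$ is not dihedral and its bounded elements form $N^0$. If $A\subset N^0$, then $M\subset\ol{N^0}$, so $\wh A=M^b\subset N^0$. Otherwise $A$ contains an element $r$ acting as a reflection, and $\wh B=\grp{N^0,r}$. If $M$ is bounded, it lies in $\grp{N^0,r}$. If not, it is dihedral with $M^0\subset N^0$, so $\ol{M^0}$ is not dihedral and $\wh A=AM^0\subset\wh B$.

For (2), if the hulls $\wh{A_k}$ increase, so do the groups $\ol{A_k}$, which are eventually equal to some $M$. From then on, $\wh{A_k}$ is constant or contains $M^0$ with index at most $2$.
\end{proof}

\begin{rem}\label{union}
If $H$ is an increasing union of thin groups $H_k$, then $H\subset\wh{H_k}$ for $k$ large.
\end{rem}

\begin{rem}\label{char}
Let $M$ be an unbounded hull, and let $i$ be large. Either $M$ fixes a unique end of $T_i$ and preserves no line, or it preserves a unique line and fixes no end. Call this end or line $\Lambda_i(M)$. It is invariant under the normalizer of $M$, and under any small group containing $M$. Two unbounded hulls in a common small group have the same $\Lambda_i$.
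\end{rem}

For $p\in L$, let $G_p^+$ be the group generated by $G_p$ and the hulls of its thin subgroups. For a bounded group $A$, set $A^+=\wh A$ if $A$ is thin. If $A$ is not thin, set $A^+=G_p^+$, where $p$ is its fixed point; this group lies in no hull. An inclusion $A\subset B$ of bounded groups gives $A^+\subset B^+$, with equality if $A$ is not thin.

By Lemma \ref{hull}(2), there is a conjugation-invariant \emph{rank} $\rho$ on hulls, with values in the non-zero ordinals, such that $\rho(M)>\rho(N)$ whenever $M\subsetneq N$. If $A$ is bounded but not thin, we give $A^+$ rank $0$.

\section{Folding}\label{folding}

\subsection{Approximations and their complexity}

An \emph{approximation} is a connected graph $Y$ with a cocompact action of $G$ without inversion, such that all stabilizers are finitely generated, vertex stabilizers are bounded, and edge stabilizers are thin. A Cayley graph is an example.

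Write $G_x^+$ for $(G_x)^+$. Let $Y^+$ be the quotient of $Y$ in which each cell $x$ is identified with $gx$ for all $g\in G_x^+$. It has the same quotient graph as $Y$, and its stabilizers are the groups $G_x^+$. The rank of a cell $x$ is $\rho(G_x^+)$; the rank of a vertex is at most that of any incident edge.

Let $Y_{\le\alpha}$ and $Y_{<\alpha}$ be the subgraphs of $Y/G$ formed by the cells of rank $\le\alpha$ and $<\alpha$. For $\alpha\ge1$, set
\[n_\alpha(Y)=\dim H_1(Y_{\le\alpha},Y_{<\alpha};\mathbb Q).\]
The \emph{complexity} of $Y$ consists of the Betti number $b_1(Y/G)$ and the finitely supported family $(n_\alpha)$. We compare complexities by $b_1$ first, and then at the largest $\alpha$ where the $n_\alpha$ differ. This is a well-ordering.

A move $Y\to Y'$ is \emph{neutral} if it induces an equivariant homotopy equivalence $Y^+\to Y'^+$. Equivariant maps and homotopies do not increase the rank of a point, so neutral moves preserve complexity. Subdivision is neutral. So is attaching a \emph{hair}: a new orbit of edges, one of which joins a vertex $v$ to a new vertex of valence one, the new edge and vertex having the same finitely generated thin stabilizer in $G_v$.

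\begin{lem}\label{fold}
Let $e_1=vu_1$ and $e_2=vu_2$ be edges of an approximation $Y$ lying in distinct orbits, with $u_1,u_2$ outside the orbit of $v$. Suppose that folding $e_1$ with $e_2$ equivariantly yields an approximation $Y'$. Then the fold is neutral, or it lowers the complexity.
\end{lem}

\begin{proof}
If $u_1$ and $u_2$ are in the same orbit, $b_1$ drops. Otherwise $b_1$ is unchanged, and the folded edge $e=vu$ has
\[G_e=\grp{G_{e_1},G_{e_2}},\qquad G_u=\grp{G_{u_1},G_{u_2}};\]
the other stabilizers do not change. Let $\alpha_1,\alpha_2,\alpha$ be the ranks of $e_1,e_2,e$. The rank of $v$ is at most $\alpha$, and $\alpha\le\min(\alpha_1,\alpha_2)$. Call $e_j$ \emph{idle} if $G_{u_j}^+=G_{e_j}^+$; if $e_j$ is not idle, $u_j$ has rank $<\alpha_j$. Up to symmetry there are four cases.

$\bullet$ \emph{Both edges are idle.} Then $G_u\subset G_e^+$, so $G_u^+=G_e^+$. Collapsing the orbits of $e_1,e_2$ in $Y^+$, and the orbit of $e$ in $Y'^+$, are equivariant homotopy equivalences onto the same graph. The fold is neutral.

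$\bullet$ \emph{Only $e_1$ is idle, and $\alpha=\alpha_2$.} Then $G_{u_1}^+=G_{e_1}^+\subset G_e^+=G_{e_2}^+$, and therefore $G_u^+=G_{u_2}^+$. The stabilizer of $u_1$ in $Y^+$ fixes the path from $u_1$ to $u_2$ through $v$. We get a homotopy inverse $Y'^+\to Y^+$ by sending $e$ to $e_2$ and extending along this path the other edges formerly attached at $u_1$. The fold is neutral.

In the two remaining cases we show that $n_{\alpha_2}$ drops, and that $n_\gamma$ is unchanged for $\gamma>\alpha_2$. Note that $n_\gamma$ is the first Betti number of the graph obtained from $Y_{\le\gamma}$ by identifying all of $Y_{<\gamma}$ to a base point.

$\bullet$ \emph{Only $e_1$ is idle, and $\alpha<\alpha_2$.} For $\gamma\ge\alpha_2$, the cells $v,u_2,e,u$ lie in the base point. If $\gamma=\alpha_1$, the edge $e_1$ joins the vertex $u_1$ to the base point, and the fold collapses it; this does not affect the Betti number. If $\gamma\ne\alpha_1$, then $e_1$ and $u_1$ are absent or lie in the base point. The edge $e_2$ lies in the base point when $\gamma>\alpha_2$. When $\gamma=\alpha_2$ it is a loop, which the fold removes.

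$\bullet$ \emph{Neither edge is idle, and $\alpha_1\le\alpha_2$.} For $\gamma>\alpha_2$ the fold takes place inside the base point. For $\gamma=\alpha_2$, the vertices $u_1,u_2$ lie in the base point. If $\alpha=\gamma$, two edges with the same endpoints are identified. If $\alpha<\gamma$, then $v$ lies in the base point and one or two loops are removed.
\end{proof}

\subsection{Approximations of least complexity}

For a connected $G$-graph $Y$, let $\Gamma_Y$ be the extension of $G$ by $\pi_1(Y)$ acting on the universal cover $\widetilde Y$. Stabilizers in $\Gamma_Y$ map isomorphically to stabilizers in $G$. A map $Y\to Y'$ induces a homomorphism $\Gamma_Y\to\Gamma_{Y'}$ over $G$. For an equivariant homotopy equivalence this is an isomorphism, and elliptic elements correspond.

\emph{From now on $Y$ is an approximation of least complexity.} We write $\Gamma^+=\Gamma_{Y^+}$, and $S^+$ for the universal cover of $Y^+$.

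\begin{prop}\label{kill}
If $\gamma\in\Gamma_Y$ has bounded image in $G$, its image in $\Gamma^+$ is elliptic in $S^+$.
\end{prop}

\begin{proof}
Take the standard presentation of $\Gamma_Y$ as the fundamental group of the graph of groups $Y/G$, with finitely many generators, and keep only the relations coming from edges. This defines a finitely presented group $\Gamma'$ mapping onto $\Gamma_Y$. It has finitely generated subgroups $K_j$ mapping onto the vertex groups, and the kernel is generated by conjugates of elements of the $K_j$.

Apply Proposition \ref{dun} to the action of $\Gamma'$ on the $T_i$, relative to the $K_j$ and to a lift of $\gamma$. Divide the resulting tree by the kernel of $\Gamma'\to\Gamma_Y$. The quotient is a tree, because the kernel is generated by elliptic elements. We obtain a $\Gamma_Y$-tree $R$ dominating every $T_i$, in which $\gamma$ and the vertex stabilizers of $\widetilde Y$ are elliptic. By Remark \ref{coll}, we may assume that each edge stabilizer of $R$ fixes an edge in some $T_i$.

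The $G$-graph $Z=R/\pi_1(Y)$ has bounded vertex stabilizers and thin edge stabilizers. A map $\widetilde Y\to R$ descends to $f:Y\to Z$, and the image of $\gamma$ is elliptic in $\widetilde Z$. If $f$ is constant on an edge $e$, we attach to $Z$ a hair with stabilizer $G_e$ and send $e$ along it and back. After subdividing $Y$ and $Z$, we may then assume that $f$ sends edges to edges, and that the vertices of $Z$ have a $G$-invariant proper $2$-colouring.

Suppose that $\gamma$ is hyperbolic in $\widetilde Y$. The lift of $f$ cannot be locally injective on its axis. So two consecutive edges of the axis project to distinct edges $e_1=vu_1$, $e_2=vu_2$ of $Y$ with $f(e_1)=f(e_2)$. Fold them. The new graph still maps to $Z$ and has finitely generated stabilizers, so it is an approximation. The translation length of $\gamma$ has decreased. After finitely many folds we reach an approximation $Y'$ such that the image of $\gamma$ is elliptic in $\widetilde{Y'}$.

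Because of the colouring, Lemma \ref{fold} applies to each fold, unless $e_2=ge_1$ with $g\in G_v$. In that case $g$ fixes $f(e_1)$, so $\grp g$ is thin. The fold is then achieved by attaching at $v$ a hair with stabilizer $\grp g$ and folding this hair with $e_1$, and the lemma applies again. Since the complexity of $Y$ is least, all moves are neutral. So $Y^+\to Y'^+$ is an equivariant homotopy equivalence, and the proposition follows.
\end{proof}

\begin{cor}\label{section}
The projection $\Gamma^+\to G$ has a section $\sigma$ such that $\sigma(H)$ is elliptic in $S^+$ for every bounded subgroup $H$.
\end{cor}

\begin{proof}
By Proposition \ref{kill}, the image of $\pi_1(Y)$ in $\pi_1(Y^+)$ consists of elliptic elements. It is trivial because $\pi_1(Y^+)$ acts freely. So $\Gamma_Y\to\Gamma^+$ factors through a section $\sigma$, which sends bounded elements to elliptic elements.

Suppose that $H$ is bounded and $\sigma(H)$ is not elliptic. There is a ray $e_1,e_2,\dots$ such that $H$ is the increasing union of the groups
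\[H_k=\{h\in H:\ \sigma(h)\text{ fixes }e_j\text{ for all }j\ge k\}.\]
Edge stabilizers of $S^+$ project to hulls. By Lemma \ref{hull}(1) and Remark \ref{union}, there is $k$ such that each $h\in H$ has a lift $h_j$ fixing $e_j$, for all $j\ge k$. Vertex stabilizers inject into $G$, so $h_j=h_{j+1}$. Also $h_j=\sigma(h)$ for $j$ large. Hence $\sigma(H)$ fixes $e_k$, a contradiction.
\end{proof}

\section{Refining the tree $S^+$}\label{refining}

\subsection{Splitting the groups $G_p^+$}

\begin{prop}\label{star}
Let $p\in L$ and $P=G_p$. The group $P^+=G_p^+$ acts on a tree $R$ with bounded edge stabilizers and small vertex stabilizers, in which all hulls of thin subgroups of $P$ and all bounded subgroups of $P^+$ are elliptic.
\end{prop}

\begin{proof}
Let $M=\wh C$, with $C\subset P$ and $M\not\subset P$. Denote by $D_i(M)$ the set of first edges of the non-degenerate segments $[p_i,mp_i]$, $m\in M$. It is non-empty for $i$ large, and invariant under $C$. One of the following holds for all large $i$:
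\begin{enumerate}
\item[(a)] $D_i(M)$ is a single edge;
\item[(b)] $M$ is dihedral, $p_i$ is on its line, and $D_i(M)$ consists of the two edges of this line at $p_i$.
\end{enumerate}
Indeed, if $M$ is locally bounded, it fixes a point or an end of $T_i$, and all the segments start in that direction. If $M$ is dihedral and $p_i$ is off its line, they all start towards the line.

Call $M$ a \emph{petal} if $C$ can be chosen to fix every edge of $D_i(M)$ for $i$ large. In case (a), $M$ is a petal. In case (b) we have $M^0\subset P$, and $K=\wh{M^0}$ is a petal. It is normal of index at most $2$ in $M$, and $M=CK$ by Lemma \ref{hull}(1). In both cases, therefore,
\begin{equation}\label{eq}
M\subset K\,N_P(K)\quad\text{for some petal }K,
\end{equation}
where $N_P$ denotes the normalizer in $P$.

\emph{Distinct maximal petals have disjoint sets $D_i$ for $i$ large.} To see this, let $M=\wh C$ and $M'=\wh{C'}$ be petals, with $C,C'$ as in the definition, and suppose that $D_i(M)$ meets $D_i(M')$ for infinitely many $i$. Then $\grp{C,C'}\subset P$ fixes a common edge, so it is thin, and its hull $N$ contains $M$ and $M'$. If $N$ satisfies (a), it is a petal. If it satisfies (b), then $\grp{C,C'}$ fixes an edge of the line of $N$, hence the whole line, and $N$ is again a petal. This proves the assertion.

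By Lemma \ref{hull}(2), each petal $K$ lies in a maximal petal $M$. This $M$ is unique because $D_i(K)\subset D_i(M)$, so $N_P(K)\subset N_P(M)$. For a maximal petal $M$, set $W_M=M\,N_P(M)$. By \eqref{eq}, the hull of any thin subgroup of $P$ lies in $P$ or in some $W_M$.

The group $W_M$ is small. If $M$ is unbounded, this follows from Remark \ref{char}. If $M$ is bounded, $W_M$ fixes the point of the fixed set of $M$ in $T_i$ closest to $p_i$.

Form a star of groups, possibly infinite, with centre $P$ and one leaf $W_M$ for each $P$-conjugacy class of maximal petals. The edge groups are $W_M\cap P=N_P(M)$. Let $\Pi$ be its fundamental group, $R$ its Bass--Serre tree, and $x\in R$ the vertex with group $P$. The natural map $\Pi\to P^+$ is onto. Send each translate $gx$ to $gp_i\in T_i$.

\emph{An element hyperbolic in $R$ is hyperbolic in $T_i$ for $i$ large.} Let $x_k$, $k\in\Z$, be the successive translates of $x$ on its axis. Fix $k$, and translate so that $x_k=x$. The neighbours of $x$ correspond bijectively to the maximal petals. So $x_{k-1}=mx$ and $x_{k+1}=m'x$, where $m,m'\notin P$ belong to distinct maximal petals. For $i$ large, the segments $[p_i,mp_i]$ and $[p_i,m'p_i]$ are non-degenerate and have distinct first edges. By periodicity, one value of $i$ works for all $k$. The images of the $x_k$ then lie in order on a line, along which our element translates.

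It follows that the kernel of $\Pi\to P^+$ consists of elliptic elements. It is thus trivial, and $P^+$ acts on $R$.

Finally, let $H\subset P^+$ be bounded. Its elements are elliptic in $R$. If $H$ is not elliptic, it is an increasing union of subgroups $H_k$ fixing rays. Each $H_k$ fixes two distinct translates of $p$, so it is thin and conjugate into $P$. Its hull is therefore elliptic in $R$. This hull contains $H$ for $k$ large by Remark \ref{union}, a contradiction.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{E}]
We call a subgroup of $\Gamma^+$ bounded or small if its image in $G$ is. The vertex stabilizers of $S^+$ are copies of hulls or of groups $G_p^+$. At a vertex of the second kind, the incident edge groups are conjugate to hulls of thin subgroups of $G_p$. So we may blow up these vertices using Proposition \ref{star}.

In the resulting $\Gamma^+$-tree, vertex stabilizers are small. For each bounded $H\subset G$, the group $\sigma(H)$ is elliptic, by Corollary \ref{section} and Proposition \ref{star}. The edges with unbounded stabilizer all come from $S^+$, so they form finitely many orbits and their stabilizers are hulls.

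Collapse these edges. By Remark \ref{char}, for $i$ large, the edges in any collapsed subtree all determine the same end or line $\Lambda_i$. The stabilizer of the subtree preserves $\Lambda_i$, so vertex stabilizers remain small.

Now let $G$ act through $\sigma$, and pass to a minimal subtree $S_1$. It has finitely many orbits of vertices, bounded edge stabilizers and small vertex stabilizers. Every bounded subgroup of $G$ is elliptic in $S_1$.

Choose $i$ so that no unbounded vertex stabilizer of $S_1$ is elliptic in $T_i$. By Lemma \ref{std}(1), there is a tree $S$ whose elliptic subgroups are those elliptic in both $S_1$ and $T_i$. Bounded subgroups are elliptic in $S$.

Conversely, let $A$ be elliptic in $S$. It lies in a vertex stabilizer $V$ of $S_1$. If $V$ is bounded, so is $A$. If not, $V$ fixes an end or preserves a line of $T_i$. Being elliptic in $T_i$, the group $A$ then has a subgroup of index at most $2$ fixing an edge of $T_i$, so it is bounded in this case too.

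It remains to collapse the edges of $S$ whose stabilizer fixes no edge in any $T_j$. By Remark \ref{coll}, this does not change the elliptic subgroups.
\end{proof}

\part{Applications}\label{p3}

We prove Theorem \ref{D} by exhibiting a Noetherian cover in each case.

\section{Equationally Noetherian groups and linear groups}

A group $G$ is \emph{equationally Noetherian} if, for each $m$, the solution sets in $G^m$ of systems of equations with coefficients in $G$ satisfy the descending chain condition. Linear groups have this property \cite[Theorem B1]{BMR99}.

\begin{proof}[Proof of case 2]
Let the law be a reduced word $w$ of length $d\ge1$. Call a subset of $G$ \emph{closed} if it is an intersection of sets of the form
\[\{x\in G:\ a_0x^{\varepsilon_1}a_1\cdots x^{\varepsilon_d}a_d=1\},\qquad a_j\in G,\quad\varepsilon_j\in\{-1,0,1\}.\]
Let $\calc$ be the family of closed subgroups satisfying $w$. It is stable under conjugation and intersection, and its members do not contain $F_2$.

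Let $X$ be the smallest closed set containing a group $A\in\cala$. Closed sets are permuted by inversion and by left and right translations. So $X^{-1}=X$ and $AX=X$. For $x\in X$, the inclusion $Ax\subset X$ then gives $Xx\subset X$. Thus $X$ is a subgroup. If all variables of $w$ but one are fixed, the values of the last one for which $w=1$ form a closed set. Passing from $A$ to $X$ one variable at a time, we see that $X$ satisfies $w$. So $X\in\calc$.

For a closed set $X$ and a pattern $\varepsilon$, consider the tuples $(a_0,\dots,a_d)$ for which the equation above holds at every $x\in X$. They form the solution set of a system of equations in $G^{d+1}$. These $3^d$ sets determine $X$, and they decrease as $X$ increases. So increasing chains of closed sets stabilize.
\end{proof}

\begin{proof}[Proof of case 1]
Let $G\subset GL_n(k)$. By case 2, it suffices to find a law common to all finitely generated subgroups $A\subset G$ not containing $F_2$. Such an $A$ is virtually solvable \cite{Tit72}. We use two classical facts \cite[Chapters 3 and 4]{Weh73}. By Platonov's theorem, $G$ has a normal subgroup $G_0$ of finite index $m$ which is residually a finite $q$-group for some prime $q$. By Zassenhaus's theorem, solvable subgroups of $GL_n(k)$ have derived length at most some $\delta=\delta(n)$.

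The group $A\cap G_0$ has a solvable normal subgroup of some finite index $r$ and derived length $s$. Its finite $q$-quotients have derived length at most $r+s$, so it is itself solvable. Hence $A$ satisfies the law obtained from the $\delta$-th derived word by replacing each variable with its $m$-th power. This law is non-trivial and does not depend on $A$.
\end{proof}

\section{Centralizers, CSA groups, relatively hyperbolic groups}

\begin{proof}[Proof of case 3]
Let $\calc$ consist of the centralizers of subsets of $G$ which are abelian. This family is stable under conjugation and intersection. An abelian group $A$ lies in its double centralizer, which is abelian. The ascending and descending chain conditions on centralizers are equivalent, so $\calc$ is a Noetherian cover.
\end{proof}

Case 3 includes all commutative transitive groups, and in particular all CSA groups.

\begin{proof}[Proof of cases 4 and 5]
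In a $K$-CSA group, finite subgroups have order at most $K$, and each infinite virtually abelian subgroup lies in a unique maximal one. Limit groups over a hyperbolic group are $K$-CSA for some $K$ \cite{GL10}. In a relatively hyperbolic group, there is $K$ such that each elementary subgroup of order greater than $K$ lies in a unique maximal elementary subgroup \cite[Section 3]{GL15}.

In both cases, let $\calc$ consist of these maximal subgroups together with all subgroups of order at most $K$. Two distinct maximal subgroups intersect in a group of order at most $K$. So $\calc$ is stable under intersection, and its chains have bounded length. Its members are small in $(\cala,\calh)$-trees and cover $\cala$.
\end{proof}

\end{document}
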